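\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Mat}{{\mathbb M}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ff}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
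\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cyc}{\mathrm{cyc}}

\title[Fluctuations around the Brown measure]
{Fluctuations around the Brown Measure:\\
Non-normal polynomials in Gaussian matrices\\
and cyclic Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We carry the description of fluctuations by cyclic Fock space over from
traces to the complex eigenvalues of non-normal matrices. For an
arbitrary polynomial in independent GUE, Ginibre, or Wishart matrices we
show that smooth linear eigenvalue statistics agree with the prediction
of the Brown measure up to an error of order $(\log N)^3$, near every
point and on every polynomial scale. After centering, and without
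normalization, the global statistics converge to a Gaussian family. Its
covariance is given by a determinant of fixed size and is an inner
product in cyclic Fock space. At almost every point of the limiting
spectrum, the limit field has a multiple of the Gaussian free field as
its scaling limit.
\end{abstract}

\maketitle

\section{Introduction}

Free probability answers two questions about a polynomial $P$ in
independent Gaussian random matrices. Voiculescu's theorem gives the
limits of its moments in terms of operators on the full Fock space.
Mingo and Speicher \cite{MS1}, building on work of Cabanal-Duvillard
\cite{C-D}, described the fluctuations of these moments by inner
products in a cyclic Fock space. If $P$ is self-adjoint, both results
are statements about eigenvalues, since a function on the real line can
be approximated by polynomials. Analytic and local refinements in the
self-adjoint setting can be found in \cite{DMB,EKN,KN,GHW}.

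Most polynomials are not normal, and then the moments do not control the
eigenvalues. Even the law of large numbers, that is, convergence to the
Brown measure as conjectured in \cite{BSS}, was open until recently.
Cook, Guionnet, and Husson \cite{CGH} treated quadratic polynomials in
Ginibre matrices, and Han \cite{Han1} removed the restriction on the
degree. Collins, Kitagawa, Miyagawa, Yuan, and Zhong \cite{CKM} proved
convergence for every polynomial in GUE matrices, and Han \cite{Han2}
extended this to non-Gaussian entries.

On the level of fluctuations the model result is the theorem of Rider
and Vir\'ag \cite{RV}: the noise in the circular law is of order one,
and inside the disc it is a Gaussian free field. Versions are known for
normal matrices \cite{AHM}, for products \cite{KOV}, and for matrices
with independent entries \cite{CES}. For a general polynomial, to our
knowledge, even the order of the fluctuations has not been determined.

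In this paper we settle the question for every polynomial in independent
GUE matrices, with no hypothesis on the polynomial or on its Brown
measure. Matrix coefficients are allowed, so that Ginibre matrices,
their adjoints, and Wishart matrices with a rational aspect ratio are
included. The fluctuations are of order one, they are Gaussian, and they
are described by the same cyclic Fock space as those of the moments.

Following Girko \cite{Gir}, we express eigenvalue statistics through
$\log|\det(P-z)|$. There are then two difficulties. First, we know
little about the edges and singularities of a general Brown measure, so
we need a bound for the determinant which does not depend on the
stability of any self-consistent equation. We obtain one from the
interpolation between Gaussian matrices and semi-circular elements of
Collins, Guionnet, and Parraud \cite{CGP}. The point is to estimate it
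in a way which is invariant under changes of basis in the coefficients.
Second, the smallest singular values make a contribution of order one,
and this has to be shown to average out over $z$. In \cite{CES} this was
done by coupling Dyson Brownian motions, which are not available for
polynomials. We estimate the covariance directly.

We borrow several further ideas. The use of overlaps of singular vectors
comes from \cite{CES,CEHS}, and their control by the expectation of a
product of two resolvents from \cite{YY,GHW}. We follow resolvents along
characteristics as in \cite{SW}. Irreducible linearizations and
Perron--Frobenius arguments are used for self-adjoint polynomials in
\cite{GHW}. Determinants similar to our covariance occur in the work of
Jury and Roman \cite{JR} on pencils in Haar unitaries.

The paper is arranged as follows. In section 3 we attach to $P-z$ a
tuple of matrices $B(z)$ of fixed size. In section 4 we state the two
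main theorems, the rate of convergence and the central limit theorem.
Section 5 contains limit theorems for regularized determinants of
arbitrary pencils, and section 6 removes the regularization. The main
theorems are proved in section 7. In section 8 we identify the Gaussian
free field in the limit.

\section{Preliminaries}

For background on free probability, operator-valued semi-circular
elements, and Brown measures we refer to \cite{MS2}.

\subsection{Some general notation}

Throughout, $X=(X_1,\dots,X_d)$ are independent $N\times N$ GUE matrices
with entries of variance $1/N$, and $N$ is large. We write $\Mat_n$ for
the complex $n\times n$ matrices, $\Tr$ for the trace, and $\tr$ for the
normalized trace. We identify $B\in\Mat_n$ with $B\otimes1$, and put
$\widehat T=(\id\otimes\tr)T$ for $T\in\Mat_n\otimes\Mat_N$.

For a tuple $C=(C_1,\dots,C_d)$ of matrices and a word $w=i_1\cdots i_m$
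we put $C_w=C_{i_1}\cdots C_{i_m}$ and $C^*=(C_1^*,\dots,C_d^*)$. We
write $C\sim C'$ if two tuples are simultaneously similar. We call $C$ a
\emph{row contraction} if $\sum C_iC_i^*\le1$.

The symbol $\lesssim$ denotes inequality up to a constant independent of
$N$. We write $\xi\prec a$ if $\|\xi\|_{L^p}\lesssim N^\delta a$ for all
$p<\infty$ and $\delta>0$. For matrices this refers to the operator
norm, and $O_\prec(a)$ denotes such a quantity. An event has
\emph{overwhelming probability} if its complement has probability
$O(N^{-p})$ for every $p$. For quantities with polynomially bounded
moments we may ignore the complement of such an event.

\subsection{Full and cyclic Fock space}

The full Fock space over $\CC^d$ has an orthonormal basis $e_w$ indexed
by words, with vacuum $\Omega=e_\emptyset$. Let $l_ie_w=e_{iw}$ and
$s_i=l_i+l_i^*$, and let $\ff$ be the vacuum state. The \emph{cyclic
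Fock space} of \cite{MS1} is spanned by vectors $[e_w]$. The inner
product $\la[e_w],[e_{w'}]\ra_\cyc$ is the number of cyclic rotations
which carry $w$ to $w'$. We use its Hilbert space completion.

\subsection{Semi-circular elements with matrix coefficients}

A \emph{system} $(A,Z)$ consists of self-adjoint
$A_1,\dots,A_d\in\Mat_n$ and $Z\in\Mat_n$ with $Y=\im Z>0$. We put
\begin{gather*}
S[x]=\sum_iA_ixA_i,\qquad h=\sum_iA_i\otimes s_i,\qquad g=(h-Z)^{-1},\\
M=(\id\otimes\ff)g,\qquad V=\im M,\qquad B_i=MA_i .
\end{gather*}
By \cite{HRS}, $M$ is the unique solution with $V>0$ of
\begin{equation}\label{dyson}
-M^{-1}=Z+S[M].
\end{equation}
Taking imaginary parts gives
\begin{equation}\label{imag}
V=M(Y+S[V])M^*=M^*(Y+S[V])M .
\end{equation}
Thus $\tilde B_i=V^{-1/2}B_iV^{1/2}$ is a strict row contraction. Since
$\|V^{1/2}M^{-1}V^{1/2}\|\le1$, we also get
\begin{equation}\label{VSV}
\Tr(VS[V])\le n .
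\end{equation}
As $l_i^*l_j=\delta_{ij}$, equation \eqref{dyson} yields the
factorization
\begin{equation}\label{factor}
M(h-Z)=\Bigl(1+\sum_iB_i\otimes l_i^*\Bigr)
\Bigl(1+\sum_iB_i\otimes l_i\Bigr),
\end{equation}
and hence
\begin{equation}\label{fock}
g\,\Omega=\sum_w(-1)^{|w|}B_wM\otimes e_w .
\end{equation}
For two systems and a rectangular matrix $T$, the matrix
$x=(\id\otimes\ff)(gTg')$ satisfies
\begin{equation}\label{twofree}
x=M\Bigl(T+\sum_iA_ixA_i'\Bigr)M' .
\end{equation}
This follows by differentiating \eqref{dyson} for their direct sum.
Finally, $\Lambda(Z)=(\Tr\otimes\ff)\log|h-Z|$ has differential
$-\re\Tr(M\,dZ)$, and
\begin{equation}\label{Lambda}
\Lambda(Z)=-\log|\det M|+\tfrac12\re\sum_i\Tr B_i^2 .
\end{equation}
Indeed, the two sides have the same differential, and their difference
tends to zero as $Z\to i\infty$.

\subsection{Semi-algebraic functions}\label{sa}

Functions defined from semi-algebraic data by first order formulas,
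including suprema and limits, are semi-algebraic. In particular $M$ is a
semi-algebraic function of $(A,Z)$. A semi-algebraic function is real
analytic outside a closed semi-algebraic null set. We use two more
standard facts \cite{BCR,DM}, in which $z$ runs through a bounded
semi-algebraic subset of $\RR^m$.

(a) If $K(z)\ge1$ is semi-algebraic, then $\{K>x\}$ has measure
$O(x^{-c})$ for some $c>0$. Indeed, $K$ is a root of a polynomial
equation, so $K\le1/|q|$ for some polynomial $q\ne0$. It follows that
$\log K$ is integrable, and that its average over a ball of radius
$\rho\le1$ is $O(\log(2/\rho))$.

(b) If $a(z,u)>0$ is semi-algebraic, then there are a constant $c>0$ and
a semi-algebraic $K$ with $u^{1/c}\le a(z,u)\le u^{-1/c}$ for
$0<u\le1/K(z)$. If $a\ge0$ and $a(z,u)\to0$ as $u\to0$ for each $z$, we
have in the same way $a(z,u)\le u^c$. The reason is that the leading
Puiseux exponent in $u$ takes only finitely many values.

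\section{Realization of determinants by irreducible pencils}

\subsection{A single pencil}

We call a tuple $C$ in $\Mat_\ell$ \emph{irreducible} if it is non-zero
and generates $\Mat_\ell$ as a unital algebra. Its \emph{pencil} is
$L(x)=1+\sum C_i\otimes x_i$. With $n=2\ell$ we put
\[
A_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
A_i=\begin{pmatrix}0&C_i\\C_i^*&0\end{pmatrix},\qquad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The self-adjoint matrix $\cL=A_0+\sum A_i\otimes X_i$ satisfies
$|\det\cL|=|\det L(X)|^2$. A matrix is \emph{even} or \emph{odd} if it
commutes or anticommutes with $\sigma$.

Let $M(\eta)$, $V(\eta)$, $B(\eta)$ belong to the system with
$Z=i\eta-A_0$. Here $g^*=-\sigma g\sigma$. Thus $V=V_1\oplus V_2$ is
even and $\re M$ is odd, and $\Tr V_1=\Tr V_2$ because $\ff$ is a trace.
Moreover $B_i^*=A_iM^*$ and $M^*A_i=\sigma B_i\sigma$, so that
\begin{equation}\label{selfdual}
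B^*\sim B .
\end{equation}

\begin{lemma}\label{limit}
Let $C$ be irreducible. Then $M(\eta)$ has an invertible limit $M(0)$ as
$\eta\to0$, and $V(0)$ is either zero or positive definite. The tuple
$B=B(0)$ is similar, by an even matrix, to a row contraction, and
\begin{equation}\label{BC}
\Bigl(1+\sum_jB_j^2\Bigr)^{-1}B_i=C_i^*\oplus C_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $0<\eta\le1$. By \eqref{dyson},
\begin{equation}\label{MA0}
M(A_0-i\eta)=1+\sum_jB_j^2 .
\end{equation}
The $\tilde B_j$ are bounded, so \eqref{Lambda} bounds $|\det M|$ from
below. Hence the bounded matrix $1+\sum\tilde B_j^2$ has a bounded
inverse, and
\[
\Bigl(1+\sum_j\tilde B_j^2\Bigr)^{-1}\tilde B_i
=V^{-1/2}\,\frac{A_0+i\eta}{1+\eta^2}\,A_iV^{1/2}
\]
is bounded. Taking even parts, we see that $V_1^{-1/2}C_i^*V_1^{1/2}$
and $V_2^{-1/2}C_iV_2^{1/2}$ are bounded. Words in $C$ span $\Mat_\ell$,
so $V_1$ and $V_2$ have bounded condition numbers. Their traces are
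equal, so the same holds for $V$. Now \eqref{MA0} shows that $M$ is
bounded. The bounded semi-algebraic functions $M(\eta)$ and
$V(\eta)/\Tr V(\eta)$ have limits, and the second limit is positive
definite. All assertions follow by letting $\eta\to0$.
\end{proof}

\begin{definition}
For irreducible $C,C'$ with limit tuples $B,B'$ we put
\[
D(C,C')=\det\Bigl(1-\sum_iB_i\otimes\overline{B_i'}\Bigr).
\]
We call $C$ \emph{inner} if $V(0)>0$. We call $C$ \emph{outer} if
$V(0)=0$ and $\sum B_i\otimes\overline{B_i}$ has spectral radius less
than one.
\end{definition}

By \eqref{selfdual} we may replace $\overline{B_i'}$ by the transpose of
$B_i'$. So $D(C,C')$ is the determinant of the linear equation
\eqref{twofree} at $\eta=0$.

If $C$ is inner, then $L(s)$ is not invertible. If $C$ is outer, then
$L(s)$ is invertible, because both factors in \eqref{factor} have
convergent Neumann series. The rate of convergence is controlled by
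$\|\sum_wB_w^*B_w\|$ and $\|\sum_wB_wB_w^*\|$. These are semi-algebraic
in $C$, so $\|L(s)^{-1}\|$ has a semi-algebraic bound.

\begin{lemma}\label{PF}
\emph{1)} Let $b,b'$ be similar to row contractions, with
$\det(1-\sum b_i\otimes\overline{b_i'})=0$. Then $b^*$ and $b'^*$ have
non-zero invariant subspaces on which they are similar.

\emph{2)} If $D(C,C')=0$, then $C\sim C'$ or $C\sim C'^*$.

\emph{3)} If $C$ is inner and $C\not\sim C^*$, then every solution of
$x=M(0)S[x]M(0)^*$ is a multiple of $V(0)$.
\end{lemma}

\begin{proof}
1) We may assume that $b,b'$ are row contractions and that
$x=\sum b_ixb_i'^*$ with $\|x\|=1$. For a unit vector
$v\in\ker(1-x^*x)$ we have $1=\sum\la xb_i'^*v,b_i^*xv\ra$. This is a
case of equality in the Cauchy--Schwarz inequality. Hence
$b_i'^*v\in\ker(1-x^*x)$ and $xb_i'^*v=b_i^*xv$.

2) By 1) and \eqref{BC}, the tuples $C\oplus C^*$ and $C'\oplus C'^*$
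have a common irreducible component.

3) By \eqref{BC}, the only candidates for proper invariant subspaces of
$B$ are the two summands of $\CC^\ell\oplus\CC^\ell$. Neither is
invariant, since the off-diagonal blocks of $B_i$ are $iV_1C_i$ and
$iV_2C_i^*$. Now $\sum\tilde B_i\tilde B_i^*=1$. The top eigenspace of a
self-adjoint solution of $y=\sum\tilde B_iy\tilde B_i^*$ is therefore
invariant under $\tilde B^*$, and $y$ is scalar.
\end{proof}

\subsection{Polynomials}

Let $P$ be an $r\times r$ matrix of non-commutative polynomials in
$x_1,\dots,x_d$.

\begin{proposition}\label{decomp}
There are an open semi-algebraic set $\cO\subset\CC$ of full measure,
finitely many holomorphic semi-algebraic families $C^j(z)$, $z\in\cO$,
of irreducible tuples, and integers $\nu_j\ge1$ with the following
properties. Let $L_z^j$ be the pencil of $C^j(z)$.

\emph{1)} For all tuples $X$ of complex $N\times N$ matrices,
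\begin{equation}\label{detfactor}
\det(P(X)-z)=\det(P(0)-z)^N\prod_j\det L^j_z(X)^{\nu_j}.
\end{equation}
The corresponding identity holds for Fuglede--Kadison determinants at
$s$, and $P(s)-z$ is invertible if and only if all $L_z^j(s)$ are.

\emph{2)} For each $j$ there is a word $u$ such that $\Tr C^j_u(z)$ has
non-vanishing derivative on $\cO$.

\emph{3)} $C^j(z)\not\sim C^{j'}(z)^*$ for all $j,j'$, and
$C^j(z)\not\sim C^{j'}(z)$ for $j\ne j'$.

\emph{4)} Each $C^j(z)$ is inner or outer.

\emph{5)} If $C$ and $C'$ are two such families, possibly for different
polynomials, then $D(C(z),C'(w))\ne0$ for almost all $(z,w)$.
\end{proposition}

\begin{proof}
We first linearize. An entry $a+bc$ can be replaced by
$\left(\begin{smallmatrix}a&b\\-c&1\end{smallmatrix}\right)$, by
adjoining a $1$ and multiplying with unipotent triangular matrices.
Repeating this, we pass from $P-z$ to a matrix of degree one in $x$.
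After dividing by its constant term, we have a pencil with coefficients
in $\CC(z)$.

Over the algebraic closure of $\CC(z)$ we bring the coefficients to
block triangular form, with diagonal blocks which have no proper
invariant subspaces. Let $C^j$ represent the similarity classes of the
non-zero diagonal blocks, and let $\nu_j$ be the multiplicities. By
Burnside's theorem each $C^j$ generates a full matrix algebra. Remove
from $\CC$ finitely many parallel rays. On the remaining simply
connected domain all algebraic functions involved are holomorphic, and
the $C^j(z)$ are irreducible and pairwise non-similar. This gives 1). In
the rest of the proof we remove closed semi-algebraic null sets from the
domain.

Drop the index $j$ and fix $z_0$. There is a non-empty word
$u=i_1\cdots i_m$ with $\Tr C_u(z_0)\ne0$. Put
$X_i=\sum_{a:\,i_a=i}e_{a,a+1}\in\Mat_m$, with indices modulo $m$. Then
$\Tr(\sum C_i(z_0)\otimes X_i)^m=m\Tr C_u(z_0)\neq0$. After rescaling
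$X$ we thus have $\det L_{z_0}(X)=0$. If the traces of all words in
$C(z)$ were constant, then $\det L_z(X)$ would vanish for all $z$, and
$P(X)$ would have infinitely many eigenvalues. This proves 2).

A non-constant holomorphic function agrees with a constant, or with an
antiholomorphic function, only on a null set. This gives 3), and with
Lemma \ref{PF} it gives 5).

Suppose that 4) fails on a set of positive measure. Then it fails on a
disc on which $M(0)$ is continuous in $z$. There $M(0)$ is odd and
self-adjoint. If $W$ is its lower left block, then $B=b'\oplus b$, where
$b_i=WC_i$ and $b'_i=W^*C_i^*$, so that $b'\sim b^*$. Moreover
\begin{equation}\label{Weq}
W=1+\sum_i(WC_i)^2 .
\end{equation}
By 3), \eqref{BC}, and Lemma \ref{PF}, the matrix
$1-\sum b_i\otimes\overline{b_i'}$ is invertible. So is therefore the
map $y\mapsto y-\sum b_iyb_i$, which is the derivative of \eqref{Weq} in
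the direction $yW$. By the implicit function theorem, $b(z)$ is
holomorphic.

Since $C$ is not outer, the positive map $x\mapsto\sum B_ixB_i^*$ has
spectral radius one, and hence the eigenvalue one. So $D(C,C)=0$, and by
the above $\det(1-\sum b_i(z)\otimes\overline{b_i(w)})$ vanishes for
$z=w$. This function is holomorphic in $(z,\bar w)$, so it vanishes
identically. By Lemma \ref{PF} and \eqref{BC} all $C(z)$ in the disc are
similar, which contradicts 2).
\end{proof}

\section{Fluctuations of eigenvalues and cyclic Fock space}

Let $\lambda_1,\dots,\lambda_{rN}$ be the eigenvalues of $P(X)$. For a
real function $f\in C_c^2(\CC)$ we put
\begin{equation}\label{girko}
\cN_P(f)=\sum_jf(\lambda_j)
=\frac1{2\pi}\int\Delta f(z)\log|\det(P(X)-z)|\,d^2z .
\end{equation}
The Brown measure of $P(s)$, with total mass $r$, is
\[
\mu_P=\frac1{2\pi}\,\Delta_z\,(\Tr\otimes\ff)\log|P(s)-z| .
\]
Our first theorem gives the order of the error up to logarithms. No
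point of the plane is excluded.

\begin{theorem}\label{main1}
Let $P$ be any matrix of polynomials, and let $a,p\ge1$. If
$f\in C^2_c(\CC)$ is supported in a disc of radius $\rho\in[N^{-a},a]$
whose centre has modulus at most $a$, then
\[
\Bigl\|\cN_P(f)-N\int f\,d\mu_P\Bigr\|_{L^p}
\lesssim(\log N)^3\,\rho^2\,\|\Delta f\|_\infty .
\]
The constant depends only on $P$, $a$, and $p$.
\end{theorem}

\begin{notation}
For $z\in\cO$ let $B^P(z)$ be the direct sum of the limit tuples of the
$C^j(z)$, each repeated $\nu_j$ times. We put
\[
\cK_{P,Q}(z,w)=-\log\Bigl|\det\Bigl(1-\sum_i
B_i^P(z)\otimes\overline{B_i^Q(w)}\Bigr)\Bigr|
\]
and
\[
\xi_P(f)=\frac1{4\pi}\sum_{m\ge1}\frac{(-1)^{m-1}}m\sum_{|u|=m}
\Bigl(\int\Delta f(z)\,\Tr B_u^P(z)\,d^2z\Bigr)\,[e_u].
\]
\end{notation}

\begin{theorem}\label{main2}
Let $P$ run through all matrices of polynomials in $d$ variables, and
$f$ through the real functions in $C_c^2(\CC)$. The random variables
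$\cN_P(f)-\EE\,\cN_P(f)$ converge jointly in distribution to a centered
Gaussian family. Its covariance is
\begin{align}
\lim_{N\to\infty}\Cov\bigl(\cN_P(f),\cN_Q(g)\bigr)
&=\frac1{16\pi^2}\iint\Delta f(z)\,\Delta g(w)\,
\cK_{P,Q}(z,w)\,d^2z\,d^2w\label{cov}\\
&=\la\xi_P(f),\xi_Q(g)\ra_\cyc .\label{covfock}
\end{align}
\end{theorem}

Both theorems are proved in section 7. Here we check that the two
expressions for the covariance make sense and agree.

\begin{lemma}\label{fockcov}
The kernel $\cK_{P,Q}$ is locally integrable, the series $\xi_P(f)$
converges, and the right-hand side of \eqref{cov} equals
\eqref{covfock}.
\end{lemma}

\begin{proof}
Let $T=\sum B_i^P(z)\otimes\overline{B_i^Q(w)}$. Its eigenvalues lie in
the closed unit disc, and $\Tr T^m$ is real by \eqref{selfdual}. The
function $\det(1-T)$ is semi-algebraic and almost everywhere non-zero.
So $\cK_{P,Q}$ is locally integrable by \ref{sa}(a).

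Since $\Tr B_u$ is invariant under rotations of $u$, the components of
degree $m$ of $\xi_P(f)$ and $\xi_Q(g)$ have inner product
\[
\frac1{16\pi^2}\iint\Delta f(z)\,\Delta g(w)\,
\frac{\Tr T^m}m\,d^2z\,d^2w .
\]
Multiply by $t^m$, sum, and let $t\uparrow1$. Dominated convergence
applies, because $|1-\lambda|/2\le|1-t\lambda|\le2$ for $|\lambda|\le1$.
For $(P,f)=(Q,g)$ all terms are non-negative, which gives the
convergence of the series. The identity follows.
\end{proof}

\begin{remark}
For the Ginibre matrix $P=(x_1+ix_2)/\sqrt2$ there is one pencil, namely
$1-P/z$. It is outer for $|z|>1$. For $0<|z|<1$ it is inner, with
$M(0)=|z|^2(A_0+iy)$ and $y^2=|z|^{-2}-1$. For $z,w$ in the unit disc
the determinant is
\[
|1-z\bar w|^2-(1-|z|^2)(1-|w|^2)=|z-w|^2 .
\]
If $f$ is supported in the disc, \eqref{cov} gives the variance
$\frac1{4\pi}\int|\nabla f|^2$ of Rider and Vir\'ag \cite{RV}.
\end{remark}

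\section{Free interpolation and abstract limit theorems}

In this section $(A,Z)$ is an arbitrary system, which may depend on $N$.
Constants do not depend on the system, except through $n$ and $d$.

Let $X_i(t)$ be independent Hermitian Brownian motions with
$X_i(1)=X_i$. Let $\EE_t$ denote the conditional expectation given the
past at time $t$. We always write $\tau=1-t$. Put
\[
H_t=\sum_iA_i\otimes X_i(t)=\sum_\alpha\beta_\alpha(t)E_\alpha ,
\]
where the $\beta_\alpha$ are standard real Brownian motions. The
$E_\alpha$ are the matrices $N^{-1/2}A_i\otimes U$, with $U$ in an
orthonormal basis of the Hermitian matrices.

Take $s$ free from $\Mat_N$, and write $\ff$ also for the free product
state. For $Z'\in\Mat_n\otimes\Mat_N$ with $\im Z'>0$ we put
\begin{align*}
g_t(Z')&=(H_t+\sqrt\tau\,h-Z')^{-1},\qquad
M_t(Z')=(\id\otimes\ff)g_t(Z'),\\
F_t(Z')&=N(\Tr\otimes\ff)\log(H_t+\sqrt\tau\,h-Z').
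\end{align*}
We omit the argument if $Z'=Z$. The element $h$ is semi-circular over
$\Mat_n\otimes\Mat_N$, with covariance $T\mapsto S[\widehat T]$. So if
$\Pi$ is the conditional expectation onto this algebra, then
\begin{equation}\label{subord}
G_t(Z'):=\Pi\,g_t(Z')=\bigl(H_t-Z'-\tau S[M_t(Z')]\bigr)^{-1}.
\end{equation}
Note that $\re F_0=N\Lambda(Z)$ and $\re F_1=\log|\det(H_1-Z)|$.

\begin{definition}
The system $(A,Z)$ is \emph{$k$-regular} if
\[
N\,Y^{1/2}VY^{1/2}\ge k\ge(\log N)^2 .
\]
We put $\|T\|_Y=\|Y^{-1/2}TY^{-1/2}\|$ and
\[
Z_t=Z+\tau S[M],\quad Y_t=\im Z_t,\quad J_t=(H_t-Z_t)^{-1},\quad
\gamma_t=\Tr(Y_t^{-1}S[V]).
\]
\end{definition}

The system $(\sqrt t\,A,Z_t)$ has the same $M$ as $(A,Z)$, and
$Y_t\ge Y$. So it is $k$-regular if $(A,Z)$ is. For a $k$-regular
system, $Y^{-1}\le NV/k$ and \eqref{VSV} give
\begin{equation}\label{gamma}
\begin{gathered}
\tau\gamma_t\le n,\qquad \Tr(Y_t^{-1}S[Y^{-1}])\le N\gamma_t/k,\\
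\int_0^1\gamma_t\,dt=\log\det(1+Y^{-1}S[V])\lesssim\log N .
\end{gathered}
\end{equation}

\begin{theorem}\label{interp}
Let $(A,Z)$ be $k$-regular.

\emph{1)} With overwhelming probability, $V/2\le\im M_t\le2V$ for all
$t$. Moreover $Y^{1/2}(M_t-M)Y^{1/2}\prec1/N$.

\emph{2)} Let $Z'$ be measurable at time $t_0$, with
$\|Z'-Z\|_Y\le1/2$. Then
\[
F_1(Z')-F_{t_0}(Z')=\int_{t_0}^1\Tr(G_t(Z')\,dH_t)+\mathcal E .
\]
In every $L^p$ with $p<\infty$, the integral is $O(\sqrt{\log N})$ and
$\mathcal E$ is $O(k^{-1}\log N)$.
\end{theorem}

\begin{proof}
Put $|T|_A^2=\sum_\alpha|\Tr(TE_\alpha)|^2$. The partial trace over
$\Mat_n$ is invariant under similarities in $\Mat_n$. Hence, for every
positive definite $Q\in\Mat_n$,
\[
|T|_A^2=\frac1N\sum_i\|(\Tr\otimes\id)(A_iT)\|_\HS^2
\le\frac nN\sum_i\|Q^{-1/2}A_iTQ^{1/2}\|_\HS^2 .
\]
Write $G=G_t(Z')$ and $M'=M_t(Z')$. If $\im(Z'+\tau S[M'])\ge Q$, then
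$GQG^*\le\im G$ and $\|Q^{1/2}GQ^{1/2}\|\le1$. We obtain
\begin{equation}\label{grad}
|GT|_A^2\le n\Tr(Q^{-1}S[\im M'])\,\|Q^{-1/2}TQ^{1/2}\|^2 .
\end{equation}

Next we apply It\^o's formula. Let $\partial_\alpha$ be the derivative
with respect to $\beta_\alpha$. From \eqref{subord},
\[
\partial_\alpha F_t=\Tr(GE_\alpha),\qquad
\partial_\alpha G=-G(E_\alpha-\tau S[\partial_\alpha M'])G .
\]
Also $(\Tr\otimes\ff)(\sqrt\tau\,hg_t)=-\tau\Tr(M'S[M'])$. So the
explicit time derivative of $F_t$ is $\frac N2\Tr(M'S[M'])$. Since
$\sum E_\alpha GE_\alpha=S[M']$, it cancels the main second order term,
and
\[
dF_t(Z')=\Tr(G\,dH_t)+\delta_t\,dt,\qquad
\delta_t=\frac\tau2\sum_\alpha
\Tr\bigl(G\,S[\partial_\alpha M']\,GE_\alpha\bigr).
\]

Consider a time at which $V/2\le\im M_t\le2V$. By Harnack's inequality,
$\im M'$ is comparable to $V$ for $\|Z'-Z\|_Y\le7/8$. We can then use
\eqref{grad} with $Q$ a small multiple of $Y_t$, and get
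\begin{equation}\label{grad2}
|G|_A^2\lesssim\gamma_t,\qquad
|GxG|_A^2\lesssim\gamma_t\|x\|_{Y_t}^2\quad(x\in\Mat_n).
\end{equation}
The derivative of $F_t$ with respect to $Z'$ in the direction
$x\in\Mat_n$ is $-N\Tr(xM')$. Apply Cauchy's estimate to the
vector-valued holomorphic function $(\partial_\alpha F_t)_\alpha$. For
$\|Z'-Z\|_Y\le3/4$ it gives
\begin{equation}\label{dM}
\sum_\alpha\|Y^{1/2}\,\partial_\alpha M'\,Y^{1/2}\|_\HS^2
\lesssim\gamma_t/N^2 .
\end{equation}
Expand the matrices in \eqref{dM} in matrix units $e_{ab}$. By
\eqref{gamma}, $\|S[Y^{-1/2}e_{ab}Y^{-1/2}]\|_{Y_t}\le N\gamma_t/k$. So
\eqref{grad2} and the Cauchy--Schwarz inequality in $\alpha$ give
\begin{equation}\label{drift}
|\delta_t|\lesssim\tau\gamma_t^2/k\lesssim\gamma_t/k .
\end{equation}

Stop the process when the inequalities $V/2<\im M_t<2V$ first fail. Use
\eqref{dM}, and apply Cauchy's estimate to \eqref{drift}. The stopped
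process $NY^{1/2}(M_t-M)Y^{1/2}$ then has quadratic variation
$O(\log N)$ and total drift $O(k^{-1}\log N)$. Stopping requires its
norm to reach $k/2$, which has probability $O(e^{-ck^2/\log N})$. This
proves 1).

Part 2) follows from \eqref{gamma}, \eqref{grad2}, \eqref{drift}, and
Burkholder's inequality. On the exceptional event we use the same
estimates with $Q$ a multiple of $Y$. Since $\im M'\lesssim Y^{-1}$ and
$\Tr(Y^{-1}S[Y^{-1}])\le nN^2$, they give deterministic polynomial
bounds.
\end{proof}

For two systems driven by the same Brownian motions, and rectangular
matrices $T,T'$ with entries in $\Mat_N$, put
\[
\Gamma_t=N(\Tr\otimes\ff)(g_tTg_t'T').
\]
Thus $\Gamma_1=\Tr(G_1TG_1'T')$.

\begin{corollary}\label{two}
Let both systems be $k$-regular. Let $T,T'$ be measurable at time $t$,
with $\|Y^{-1/2}TY'^{-1/2}\|\le1$ and $\|Y'^{-1/2}T'Y^{-1/2}\|\le1$.
Then
\[
\Gamma_1-\Gamma_t\prec1,\qquad \EE_t\Gamma_1-\Gamma_t\prec1/k .
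\]
\end{corollary}

\begin{proof}
The direct sum of the systems is $k$-regular. Add the off-diagonal
blocks $aT$ and $bT'$ to $Z\oplus Z'$. Then $\Gamma_t$ is
$-\partial_a\partial_bF_t$ at $a=b=0$. Apply Theorem \ref{interp} and
Cauchy's formula on $|a|=|b|=1/2$.
\end{proof}

The martingales $\int\Tr(T\,dH_t)$ and $\int\Tr(T'\,dH'_t)$ have bracket
$\int\{T,T'\}\,dt$, where
\begin{equation}\label{bracket}
\begin{split}
\{T,T'\}&=\sum_i\tr\bigl[(\Tr\otimes\id)(A_iT)\,
(\Tr\otimes\id)(A_i'T')\bigr]\\
&=\frac1N\sum_{i,a,b}\Tr(T\,e_{ab}A_i'\,T'\,e_{ba}A_i).
\end{split}
\end{equation}

\begin{theorem}\label{szego}
For two $k$-regular systems,
\[
\re\int_0^1\{G_t,G_t'\}\,dt
=-\log\Bigl|\det\Bigl(1-\sum_iB_i\otimes(B_i')^{\mathsf T}\Bigr)\Bigr|
+O_\prec(1/k).
\]
The left-hand side is $O(\log N)$ in $L^1$.
\end{theorem}

\begin{proof}
The last statement follows from \eqref{gamma} and \eqref{grad2}. We have
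$G_t-J_t=G_t\Theta J_t$ with $\Theta=\tau S[M_t-M]$. By Theorem
\ref{interp} and \eqref{gamma}, $\|\Theta\|_{Y_t}\prec1/k$. So
\eqref{grad} gives $|G_t-J_t|_A\prec\sqrt{\gamma_t}/k$, and we may
replace $G_t,G_t'$ by $J_t,J_t'$.

The expression $\{J_t,J_t'\}$ does not change under a congruence
$(A,Z)\mapsto(xAx^*,xZx^*)$ of either system. For fixed $t$ we may thus
assume $Y_t=1$ and $Y_t'=1$. Then $\|A_i\|^2\le N\gamma_t/k$ by
\eqref{gamma}. Apply Corollary \ref{two}, from time zero, to the systems
$(\sqrt t\,A,Z_t)$ and $(\sqrt t\,A',Z'_t)$ and to each term of
\eqref{bracket}. Up to an error $O_\prec(\sqrt{\gamma_t\gamma_t'}/k)$,
it replaces $\{J_t,J_t'\}$ by the same expression in the free
resolvents.

For $a,b$ in the von Neumann algebra of $s$, $\ff(ab)$ pairs the
coefficient of a word in $a\Omega$ with that of the reversed word in
$b\Omega$. By \eqref{fock}, the free expression is therefore
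\[
\sum_{m\ge1}t^{m-1}\,
\Tr\Bigl(\sum_iB_i\otimes(B_i')^{\mathsf T}\Bigr)^m .
\]
Integration over $t$ finishes the proof.
\end{proof}

\section{Small singular values}

Let $C=C(z)$ be one of the families of Proposition \ref{decomp}, with
$z$ in the intersection of $\cO$ and a fixed disc. By section 3 and
\ref{sa}(b), there are $\theta>0$ and a semi-algebraic function
$K=K(z)\ge2$ such that, for $0\le\eta\le1$,
\begin{equation}\label{K1}
\|C_i\|,\ \|M(\eta)\|,\ \|S[1]^{-1}\|\le K,\qquad
\|M(\eta)-M(0)\|\le K\eta^\theta .
\end{equation}
In the outer case we also require $\|L(s)^{-1}\|\le K$. In the inner
case, by Lemma \ref{PF}, we can require
\begin{equation}\label{K2}
V(\eta)\ge1/K,\qquad
\|x\|\le K\|x-M(0)S[x]M(0)^*\|\quad\text{if }\Tr x=0 .
\end{equation}
We enlarge $K$ finitely many times in the next subsection.

\subsection{General estimates}

The bounds here depend on $z$ only through $\log K$. This is what will
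allow us to integrate over the singularities.

\begin{lemma}\label{least}
For every $p<\infty$ we have
$\bigl\|\log^+\|L(X)^{-1}\|\bigr\|_{L^p}\lesssim\log(NK)$.
\end{lemma}

\begin{proof}
Let $\iota:\CC^\ell\to\CC^{\ell(d+1)}$ be the inclusion. Consider tuples
$y$ of maps between these two spaces such that each $\iota^*y_i$ is
self-adjoint. Call $y$ singular if
$L(y)=1\otimes\iota+\sum C_i\otimes y_i$ has a kernel. Let $a(z,u)$ be
the infimum of $1$ and of the least singular values of $L(y)$, over all
$y$ with $\max\|y_i\|\le1/u$ and with distance at least $u$ from the
singular tuples. By compactness $a>0$. By \ref{sa}(b),
$a(z,u)\ge u^{1/c}$ for $u\le1/K$.

Suppose that $\max\|X_i\|\le1/u$ and $\|L(X)v\|<u^{1/c}$ for a unit
vector $v$. The $\ell$ components of $v$ lie in a subspace
$\cU\subset\CC^N$ of dimension $\ell$, and $\cU+\sum X_i\cU$ lies in a
subspace of dimension $\ell(d+1)$. The restriction of $X$ to $\cU$ is
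then within distance $u$ of a singular tuple. Extending the difference
to Hermitian matrices, we find that $X$ has Hilbert--Schmidt distance
$O(u)$ from the real algebraic set $\{\det L=0\}$. This set is proper,
since $L(0)=1$.

We use the following consequence of \cite[Theorem 1.1]{BL}. A uniform
point in a ball of radius $R$ in $\RR^m$ is within distance $u$ of a
proper algebraic subset, defined by polynomials of degree at most $q$,
with probability $O(mqu/R)$. A standard Gaussian vector is a mixture of
uniform points in balls, with $\EE R^{-1}\le1$. Here $m=dN^2$ and
$q=\ell N$, and the coordinates are scaled by $\sqrt N$. Thus
$\|L(X)^{-1}\|>u^{-1/c}$ has probability $O(N^4u)$ for all $u\le1/K$.
\end{proof}

Let $Y>0$, and let $\mu_j$ be the eigenvalues of $Y^{-1/2}\cL Y^{-1/2}$.
Comparing $\log(1+\mu_j^{-2})$ with $(1+\mu_j^2)^{-1}$ gives
\begin{equation}\label{unreg}
0\le\log\frac{|\det(\cL-iY)|}{|\det\cL|}
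\lesssim\log\bigl(2+\|Y\|\,\|\cL^{-1}\|\bigr)\,
\Tr\bigl(Y\im(\cL-iY)^{-1}\bigr).
\end{equation}

\begin{proposition}\label{conc}
For every $p<\infty$,
\[
\bigl\|\log|\det L(X)|-N(\Tr\otimes\ff)\log|L(s)|\bigr\|_{L^p}
\lesssim(\log N)^2\log(NK).
\]
\end{proposition}

\begin{proof}
Write $\Lambda_Y=\Lambda(iY-A_0)$. Its differential is $\Tr(V\,dY)$, so
it is increasing in $Y$. By \eqref{K1}, its limit
$\Lambda_0=2(\Tr\otimes\ff)\log|L(s)|$ is finite, and
$\Lambda_\eta-\Lambda_0\le nK\eta$ for scalar $\eta\le1$.

We first choose $Y$. Let $0<u\le1/2$. Since $\Lambda_Y\ge\log\det Y$ and
$\Lambda_Y\ge\Lambda_0$, the function $\Lambda_Y-2u\log\det Y$ is
bounded below. The positive definite matrices form a complete manifold
for the invariant metric. So the gradient of this function, whose norm
is $\|Y^{1/2}VY^{1/2}-2u\|_\HS$, takes arbitrarily small values. Hence
there is $Y$ with
\[
u<Y^{1/2}VY^{1/2}<3u .
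\]
The infimum of $\|Y\|$ over all such $Y$ is semi-algebraic in $(z,u)$
and locally bounded in $u$. By \ref{sa}(b) we can take
$\|Y\|\le Ku^{-1/c}$.

Put $k=(\log N)^2$ and $u=k/N$. The system is $k$-regular. By Theorem
\ref{interp}, $\log|\det(\cL-iY)|-N\Lambda_Y$ is $O(\sqrt{\log N})$ in
$L^p$, and the trace in \eqref{unreg} is $O(k)$ in $L^{2p}$. By Lemma
\ref{least}, the right-hand side of \eqref{unreg} is $O(k\log(NK))$ in
$L^p$.

It remains to compare $\Lambda_Y$ and $\Lambda_0$. By the spectral
theorem, $y\frac d{dy}\Lambda_{yY}$ is increasing in $y$. So it is at
most $3nu$ for $y\le1$. With $y^{-1}=NK(1+\|Y\|)$ we get
\[
0\le N(\Lambda_Y-\Lambda_0)\le3nk\log(1/y)+NnKy\|Y\|
\lesssim k\log(NK).\qedhere
\]
\end{proof}

From now on we assume that $K$ is at most a fixed power of $\log N$.
Powers of $K$ are then absorbed by $\prec$. We put $\eps=1/1000$ and
\[
\eta=\begin{cases}N^{-1/3}&\text{if $C$ is outer,}\\
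N^{-1+\eps}&\text{if $C$ is inner,}\end{cases}
\qquad R=\log\frac{|\det\cL|}{|\det(\cL-i\eta)|}.
\]
In both cases the system with $Z=i\eta-A_0$ is $N^{\eps/2}$-regular. In
the outer case this follows from $V(\eta)\gtrsim\eta/K^2$. By Theorem
\ref{interp} and Proposition \ref{conc},
\begin{equation}\label{varR}
\Var R\lesssim(\log N)^6 .
\end{equation}
The rest of this section proves that the remainders of two pencils
decouple.

\begin{theorem}\label{decouple}
If $K$, $K'$, and $|D(C,C')|^{-1}$ are at most a fixed power of
$\log N$, then $\Cov(R,R')\prec N^{-\eps}$.
\end{theorem}

\subsection{Outer case}

Let $C$ be outer. We apply \cite[Theorem 2.1]{BBH} to $\cL$. Its
variance parameter is $O(K)$ and its covariance parameter is
$O(KN^{-1/2})$. The theorem then says that, with overwhelming
probability, the spectrum of $\cL$ is within $N^{-1/5}$ of that of
$A_0+h$. On this event $R=\Tr\chi(\cL)$, where
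\[
\chi(\mu)=-\tfrac12\log\bigl(1+\eta^2/\max(|\mu|,(2K)^{-1})^2\bigr).
\]
The Lipschitz constant of $\chi$ is $\prec\eta^2$. The Gaussian
Poincar\'e inequality gives $\Var R\prec\eta^4$. By \eqref{varR}, this
proves Theorem \ref{decouple} if one of the two tuples is outer.

\subsection{Inner case}

Let $C$ be inner, and put $G(y)=(\cL-iy)^{-1}$. We use the systems with
$Z=iy-A_0$ and $y\ge\eta$. For these, $Y_t\ge(y+\tau)/K^2$, and the
system $(\sqrt t\,A,Z_t)$ is $N(y+\tau)/K^3$-regular. All the resolvents
$g_t$, $G_t$, $J_t$ satisfy $T^*=-\sigma T\sigma$.

\begin{lemma}\label{iso}
For $\eta\le y\le1$ we have $\EE_t\im G(y)\le2\im J_t+\zeta$, with a
scalar $\zeta\prec N^{-100}$.
\end{lemma}

\begin{proof}
We have $J_1=G(y)$ and
\[
dJ_t=-J_t\,dH_t\,J_t+J_t\,S[\widehat J_t-M]\,J_t\,dt .
\]
Theorem \ref{interp}, applied to $(\sqrt t\,A,Z_t)$, gives
$\widehat J_t-M\prec(N(y+\tau))^{-1}$. Both $J_tJ_t^*$ and $J_t^*J_t$
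are at most $K^2(y+\tau)^{-1}\im J_t$. With overwhelming probability,
the drift of $\la\im J_t\,v,v\ra$ is therefore at most
\[
N^{-1+\eps/2}(y+\tau)^{-2}\,\la\im J_t\,v,v\ra
\]
for all vectors $v$. The prefactor has time integral at most
$N^{-\eps/2}$. Take conditional expectations and apply Gronwall's
inequality.
\end{proof}

The next lemma says in particular that left and right singular vectors
near zero are almost orthogonal. This remains true after inserting a
matrix which is known before time one. Put
\[
\eta_1=N^{-2/3},\qquad \Phi=\eta_1\im G(\eta_1)
=\eta_1^2(\cL^2+\eta_1^2)^{-1}.
\]

\begin{lemma}\label{overlap}
Let $\tau\ge N^{-1/4}$, and let $T$ be measurable at time $t$ with
$\|T\|\le1$. Assume that either $T$ is odd, or $t=0$ and $T\in\Mat_n$
satisfies
\begin{equation}\label{regular}
\Tr(TV(\eta_1))=\Tr(\sigma TV(\eta_1))=0 .
\end{equation}
Then $\EE\,\|\Phi^{1/2}T\Phi^{1/2}\|_\HS^2\prec N^{-1/3}\tau^{-3}$.
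\end{lemma}

\begin{proof}
We use the system with $y=\eta_1$. Both hypotheses are preserved under
adjoints and under multiplication by $\sigma$. Since
$G_1^*=-\sigma G_1\sigma$, it suffices to bound
$\eta_1^2\,\EE\Tr(G_1TG_1^*T')$ for $T,T'$ as in the lemma. By Corollary
\ref{two} this equals
\[
\eta_1^2\,\EE\Tr\bigl(\Pi(g_tTg_t^*)\,T'\bigr)+O_\prec(N^{-1/3}).
\]
As $N\eta_1^2=N^{-1/3}$, we have to show that the last trace is
$\prec N\tau^{-3}$.

Put $x=\eta_1(\id\otimes\ff)(g_tTg_t^*)$ and $V_t=\im M_t$. Then
$x\prec1$, because $\eta_1g_tg_t^*=\im g_t$. Also $G_t\prec1/\tau$ by
Theorem \ref{interp}. Differentiating \eqref{subord} in the direction
$T\sigma$, and taking its imaginary part, gives the two identities
\begin{equation}\label{twoid}
\begin{split}
\eta_1\Pi(g_tTg_t^*)&=G_t(\eta_1T+\tau S[x])G_t^*,\\
\im G_t&=G_t(\eta_1+\tau S[V_t])G_t^* .
\end{split}
\end{equation}
Choose the scalar $c\prec1$ so that $x'=x-cV_t$ has trace zero. Let
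$\cG[b]=(\id\otimes\tr)(G_tbG_t^*)$ for $b\in\Mat_n$. By \eqref{twoid},
\[
x'=\tau\,\cG[S[x']]+O_\prec(\eta_1\tau^{-2}).
\]

We have $G_t-J_t=\tau G_tS[M_t-M]J_t\prec N^{-1/3}/\tau$. Together with
Corollary \ref{two} for $(\sqrt t\,A,Z_t)$, this gives
$\tau(\cG-\cG_0)\prec N^{-1/12}$. Here $\cG_0$ is the corresponding free
quantity, which by \eqref{twofree} satisfies
\[
\cG_0[b]=M\bigl(b+tS[\cG_0[b]]\bigr)M^* .
\]
With $e=x'-\tau\cG_0[S[x']]$, this identity yields
\[
x'-MS[x']M^*=e-tMS[e]M^* .
\]
By \eqref{K1} and \eqref{K2} we get
\[
\|x'\|\le O_\prec(\eta_1\tau^{-2})
+O_\prec(N^{-1/12}+\eta_1^\theta)\,\|x'\| ,
\]
and hence $x'\prec\eta_1\tau^{-2}$. Now \eqref{twoid} shows that
\[
\Pi(g_tTg_t^*)=c\,\eta_1^{-1}\im G_t+O_\prec(\tau^{-3}).
\]
Finally $\Tr(\im G_t\,T')=0$ under either hypothesis, since $\im G_t$ is
even and $\im G_0=V(\eta_1)$.
\end{proof}

We shall use this below the scale of the level spacing. Put
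$\eta_0=N^{-1-4\eps}$. For $\eta_0\le y\le\eta$ we have
\begin{equation}\label{split}
\begin{split}
G(y)&=\re G(\eta)+\frac{iy}\eta\im G(\eta)+\Psi_y,\\
\Psi_y&=(\eta^2-y^2)\,G(y)(\cL^2+\eta^2)^{-1}.
\end{split}
\end{equation}
Here $|\Psi_y|\Phi^{-1}\le|G(y)|\le N^{5\eps}|G(\eta)|$, and
$\|G(\eta)\|_\HS^2\prec N/\eta$. So, with overwhelming probability, all
matrices $T$ satisfy
\begin{equation}\label{micro}
N^{-1}|\Tr(T\Psi_y)|\le N^{5\eps}\,\|\Phi^{1/2}T\Phi^{1/2}\|_\HS .
\end{equation}

\begin{lemma}\label{wegner}
Let $R_0=\log|\det\cL|-\log|\det(\cL-i\eta_0)|$. Then
$\EE R_0^2\prec N^{-2\eps}$.
\end{lemma}

\begin{proof}
Put $y=N^{-1-2\eps}$, $V=V(\eta_1)$, and $\widehat G=\widehat{G(y)}$.
Write $\widehat G=iaV+x$ with $a\ge0$ and $\Tr x=0$. Since $L(X)$ is a
square matrix, also $\Tr(\sigma x)=0$. Any $T\in\Mat_n$ can be made to
satisfy \eqref{regular} by subtracting multiples of $1$ and $\sigma$.
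This does not change $\Tr(Tx)$, and afterwards
$\Tr(Tx)=\Tr(T\widehat G)$. So \eqref{split}, \eqref{micro}, and Lemma
\ref{overlap} give $\EE\|x\|^2\prec1$.

Gaussian integration by parts in $(\cL-iy)G(y)=1$ gives
\[
\EE\Tr(\widehat GS[\widehat G])=-n+\EE\Tr((A_0-iy)\widehat G).
\]
The coefficient of $-a^2$ on the left is $\Tr(VS[V])\ge K^{-3}$. Thus
$\EE a^2\prec1+(\EE a^2)^{1/2}$, and so $\EE a^2\prec1$. If $\cL$ has an
eigenvalue in $[-y,y]$, then $a\Tr V\ge(2Ny)^{-1}$. This event therefore
has probability $\prec N^{-4\eps}$.

By \eqref{unreg} and Lemma \ref{least}, $|R_0|\le|R|\prec N^\eps$. So
the event contributes $O_\prec(N^{-2\eps})$ to $\EE R_0^2$. On its
complement,
\[
|R_0|\le\eta_0^2\Tr\cL^{-2}\le2(\eta_0/y)^2\,\eta\Tr\im G(\eta)
\prec N^{-3\eps}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{decouple} for two inner tuples]
By Lemma \ref{wegner} and \eqref{varR}, we may replace $R$ by $R-R_0$,
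and likewise for $R'$. This is the trace of a smooth function of $\cL$,
whose derivative is $\re\Psi_{\eta_0}$. With
$W_t=\EE_t\re\Psi_{\eta_0}$, the Clark--Ocone formula gives
\[
\Cov(R-R_0,R'-R_0')=\int_0^1\EE\{W_t,W_t'\}\,dt .
\]
The matrix $W_t$ is self-adjoint and odd. For every $y\in[\eta,1]$ we
have $|\Psi_{\eta_0}|\le(y/\eta_0)\im G(y)$. So by Lemma \ref{iso},
\begin{equation}\label{dom}
\pm W_t\le(y/\eta_0)(2\im J_t+\zeta),
\end{equation}
where $J_t$ belongs to the parameter $y$. We divide the time interval
into three parts.

First let $\tau\ge N^{-11\eps}$. Taking $y=\eta$ gives
$W_t\prec N^{5\eps}/\tau$. Apply \eqref{micro} and Lemma \ref{overlap}
to $W_t/\|W_t\|$. We obtain
\[
N^{-1}\EE\Tr W_t^2=N^{-1}\re\EE\Tr(W_t\Psi_{\eta_0})
\prec N^{10\eps-1/6}\tau^{-5/2}\le N^{-1/10}.
\]
The same holds for $W_t'$. By \eqref{bracket}, these times contribute
$O_\prec(N^{-1/10})$.

Now let $\tau\le N^{-11\eps}$ and $\eta\le y\le\eta_1$. Consider
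equation \eqref{twofree} for the systems $(\sqrt t\,A,Z_t)$ and
$(\sqrt t\,A',Z_t')$. By \eqref{K1}, its determinant differs from
$D(C,C')$ by $O_\prec(\tau+y^\theta)$. Its solution is therefore
$\prec\|T\|$. Since $2i\im J_t=J_t+\sigma J_t\sigma$, Corollary
\ref{two} gives, for scalar rectangular matrices $T$,
\[
N^{-1}\EE\Tr(\im J_t\,T\,\im J_t'\,T^*)
\prec\bigl(1+N^{-2}(y+\tau)^{-3}\bigr)\|T\|^2 .
\]
An inequality $\pm W\le Q$ implies $W=Q^{1/2}UQ^{1/2}$ with $\|U\|\le1$.
Hence \eqref{bracket}, \eqref{dom}, and the Cauchy--Schwarz inequality
give
\[
\EE\,|\{W_t,W_t'\}|\prec(y/\eta_0)^2\bigl(1+N^{-2}(y+\tau)^{-3}\bigr).
\]
For $N^{-1+10\eps}\le\tau\le N^{-11\eps}$ we take $y=\eta$. The integral
over these times is $\prec N^{10\eps}(N^{-11\eps}+N^{-20\eps})$. For
$\tau\le N^{-1+10\eps}$ we take $y=\eta_1$, and the integral is
$\prec N^{-1/3+18\eps}$. The sum of the three parts is
$\prec N^{-\eps}$.
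\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

We take one function $K(z)$ which serves all the pencils involved.

\subsection{Proof of Theorem \ref{main1}}

By \eqref{girko}, Propositions \ref{decomp} and \ref{conc}, and
Minkowski's inequality, the left-hand side is at most a constant times
\[
(\log N)^2\int|\Delta f(z)|\,\log(NK(z))\,d^2z .
\]
By \ref{sa}(a), the average of $\log K$ over the disc is $O(\log N)$.
This gives the claim. \qed

\subsection{Proof of Theorem \ref{main2}}

It suffices to treat a real linear combination of the statistics. By
\eqref{detfactor} and \eqref{girko}, up to a constant it has the form
\[
\Xi=\sum_j\int f_j(z)\,\log|\det\cL_z^j|\,d^2z .
\]
Here $j$ runs through finitely many families of pencils. Each $f_j$ is a
multiple of $\nu_j\Delta f/4\pi$ for one of the test functions $f$. Put
$D_{jj'}(z,w)=D(C^j(z),C^{j'}(w))$ and
\[
v=-\sum_{j,j'}\iint f_j(z)f_{j'}(w)\log|D_{jj'}(z,w)|\,d^2z\,d^2w .
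\]
We show that $\Var\Xi\to v$, and that $\Xi-\EE\Xi$ converges to a
centered Gaussian variable of variance $v$.

Call $z$ \emph{good} if $K(z)\le(\log N)^b$. Call a pair of good points
\emph{good} if all $|D_{jj'}(z,w)|\ge(\log N)^{-b}$. By Proposition
\ref{decomp} and \ref{sa}(a), we can fix $b$ so large that the other
points and pairs form sets of measure $O((\log N)^{-8})$. By Proposition
\ref{conc}, the points which are not good contribute $o(1)$ in $L^2$ to
$\Xi-\EE\Xi$.

At a good point we write $\log|\det\cL|=\log|\det(\cL-i\eta)|+R$, as in
section 6. The variance of $\sum_j\int_{\rm good}f_jR^j\,d^2z$ is a
double integral of covariances. Good pairs contribute
$O_\prec(N^{-\eps})$ by Theorem \ref{decouple}. The remaining pairs
contribute $O((\log N)^{-2})$ by \eqref{varR}. Theorem \ref{interp} now
shows that, up to $o(1)$ in $L^2$, $\Xi-\EE\Xi$ is the value at time one
of the continuous martingale
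\[
\sum_j\int_{\rm good}f_j(z)\int_0^{\,\cdot}
\Tr\bigl(G_t^{j,z}\,dH_t^{j,z}\bigr)\,d^2z .
\]
This martingale is real, because $G_t^*=-\sigma G_t\sigma$ and $H_t$ is
odd.

We compute its bracket at time one by Theorem \ref{szego}. Pairs which
are not good contribute $O((\log N)^{-7})$ in $L^1$. For a good pair,
\eqref{K1} and \eqref{selfdual} show that the determinant in Theorem
\ref{szego} is $D_{jj'}(z,w)(1+o(1))$, uniformly. Hence the bracket
converges to $v$ in $L^1$. This gives the convergence of the variance,
and the martingale central limit theorem gives the convergence in
distribution. Formula \eqref{cov} follows by polarization, and
\eqref{covfock} is Lemma \ref{fockcov}. \qed

\section{Local form of the fluctuations}

The kernel $\cK_{P,P}$ depends on the polynomial, but its singularity on
the diagonal is the same as for a Ginibre matrix. Put
\[
\kappa(z)=\sum_{j:\ C^j(z)\text{ inner}}\nu_j^2 .
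\]
By Proposition \ref{decomp}, a point $z\in\cO$ lies in the spectrum of
$P(s)$ if and only if $\kappa(z)\ge1$.

\begin{theorem}\label{gff}
For every $z_0$ outside a closed semi-algebraic null set, the function
\[
\cK_{P,P}(z,w)+\kappa(z_0)\log|z-w|^2
\]
extends to a real analytic function near $(z_0,z_0)$. Consequently, if
$f\in C_c^2(\CC)$ is real and $f_\rho(z)=f((z-z_0)/\rho)$, then
\[
\lim_{\rho\to0}\ \lim_{N\to\infty}\Var\cN_P(f_\rho)
=\frac{\kappa(z_0)}{4\pi}\int|\nabla f|^2\,d^2z .
\]
\end{theorem}

\begin{proof}
We may assume that, near $z_0\in\cO$, each family is of constant type
and its matrix $M=M(0)$ is real analytic. By Proposition \ref{decomp}
and Lemma \ref{PF}, $D_{jj'}(z_0,z_0)\ne0$ unless $j=j'$ and $C^j$ is
inner. So let $C$ be an inner family, and put $D=D(C(z),C(w))$. We have
to show that $D/|z-w|^2$ is real analytic and does not vanish. Primes
refer to the point $w$.

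Extend all functions holomorphically, treating $z,\bar z,w,\bar w$ as
independent variables. Let $p_1,p_2$ be the two block projections. If
$z=w$, then $A_ip_2=p_1A_i'$ for $0\le i\le d$. By \eqref{dyson}, the
matrix $x=Mp_1-p_2M'$ then satisfies
\[
x=M\Bigl(\sum_iA_ixA_i'\Bigr)M' .
\]
It is non-zero, since its upper left block is close to $iV_1$. Thus $D$
vanishes for $z=w$. Exchanging $p_1$ and $p_2$, we see that it also
vanishes for $\bar z=\bar w$. Hence $D$ is divisible by
$(z-w)(\bar z-\bar w)$.

For the lower bound we return to the real variables. We have
$\sum\tilde B_i\tilde B_i^*=1$. By \eqref{imag}, the positive definite
matrix $Q=V^{1/2}S[V]V^{1/2}$ satisfies $\sum\tilde B_i^*Q\tilde B_i=Q$.
The map $x\mapsto\sum\tilde B_ix\tilde B_i^*$ has bounded powers, so by
Lemma \ref{PF} its eigenvalue one is algebraically simple. For $z,w$
near $z_0$ we therefore have
\[
\sum_i\tilde B_ix\tilde B_i'^*=\lambda x,
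\]
with $x$ close to $1$ and $|1-\lambda|\lesssim|D|$. Expanding the
squares gives
\[
\sum_i\|Q^{1/2}(\tilde B_ix-x\tilde B_i')\|_\HS^2
=2(1-\re\lambda)\Tr(Qxx^*)\lesssim|D| .
\]
By \eqref{BC}, the lower right block of $x$ thus intertwines tuples
similar to $C(z)$ and $C(w)$, up to an error $O(|D|^{1/2})$. For the
word $u$ of Proposition \ref{decomp} we obtain
\[
|z-w|\lesssim|\Tr C_u(z)-\Tr C_u(w)|\lesssim|D|^{1/2} .
\]
This proves the first assertion. The second follows from \eqref{cov},
since $\int\Delta f=0$ and $\Delta\log|z|=2\pi\delta_0$.
\end{proof}

\begin{remark}
Let $P$ be a non-constant scalar polynomial which is not of the form
$q(P_0)$ with $q$ a one-variable polynomial of degree at least two. By
\cite[Corollary 4.1]{Vol}, $\det(P(X)-z)$ is an irreducible polynomial
in the entries of $X$, for large $N$ and all but finitely many $z$. We
saw in the proof of Proposition \ref{decomp} that each factor
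$\det L_z^j(X)$ is non-constant for large $N$. So there is exactly one
factor in \eqref{detfactor}, and $\kappa=1$ almost everywhere on the
spectrum of $P(s)$. For these polynomials the scaling limit in Theorem
\ref{gff} is the field of Rider and Vir\'ag, with the same constant.
\end{remark}

\end{document}
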